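\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lsa}{\lessapprox}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The cubic Schr\"odinger equation in $\dot H^{1/2}$]
{On Global Existence for the Cubic Schr\"odinger Equation in $\dot H^{1/2}(\R^3)$}
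\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solution to
$$i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=f,\qquad (t,x)\in\R\times\R^3,$$
is global for every $f$ in the critical space $\dot H^{1/2}(\R^3)$. No smallness, symmetry or a priori bound is assumed. If $f$ also has finite mass, we deduce that $u$ scatters and obeys a nonlinear form of the local smoothing identity and of the uniqueness criterion of Vega and Visciglia.
\end{abstract}

\maketitle

Our subject is the defocusing cubic equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=f,\qquad (t,x)\in\R\times\R^3.
\end{equation}
Its scaling preserves the norm $\|f\|_{\dot H^{1/2}}=\||D|^{1/2}f\|_{L^2}$. By the local theory (see \cite{CW}, \cite{KM}), each $f\in\dot H^{1/2}$ has a unique maximal solution in $C_t\dot H^{1/2}\cap L^5_{t,loc}L^5_x$. The Strichartz norms of $|D|^{1/2}u$ are locally finite, and the solution can be continued as long as its $L^5_{t,x}$ norm is finite.

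For the linear equation, the same norm is the one measured by the local smoothing estimate of \cite{CS}, \cite{Sj}, \cite{V}. Indeed Vega and Visciglia \cite{VV} showed that
\begin{equation}\label{vv}
\lim_{R\to\infty}\frac1R\int_\R\int_{|x|<R}|\partial_re^{it\Delta}f|^2\,dxdt=\|f\|^2_{\dot H^{1/2}}.
\end{equation}

For \eqref{nls} no known conservation law controls this norm. This leaves two questions: whether all solutions are global, and whether an identity like \eqref{vv} holds for them. Kenig and Merle \cite{KM} proved global existence and scattering \emph{assuming} that the $\dot H^{1/2}$ norm stays bounded. Unconditional results have been proved for data in $H^s$ with $s>11/13$ \cite{B}, $s>4/5$ \cite{CKSTT}, $s>5/7$ \cite{D1}, and $s>1/2$ in the radial case \cite{D2}. Recently Su and Zhao \cite{SZ} reached every $s>1/2$ without symmetry. Here we treat the critical exponent.

\vspace{0.1cm}
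\noindent{\bf Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $L^qL^p$ for $L^q(I;L^p)$ on the time interval $I$ at hand. We set $F(u)=|u|^2u$ and $\LL=i\partial_t+\Delta$. The time frequency $\tau$ is normalized so that $\LL$ has symbol $\tau-|\xi|^2$. \emph{Spectrum} means support in $\xi$, unless we say temporal spectrum. Further,
$$e(u)=|\nabla u|^2+\tfrac12|u|^4,\qquad q(u)=-2\Re(\bar u_t\nabla u),\qquad E(u)=\int e(u)\,dx.$$
Let $0\le\varphi\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\Pi_L=\varphi(|D|/L)$. For a solution $u$ and dyadic $L$ we put
$$h_L=(1-\Pi_L)u,\qquad u_L=(\Pi_L-\Pi_{L/2})u,\qquad \sigma(L,I)=\|h_L\|_{L^2(I;L^6)}.$$
A \emph{free wave} is $\Phi=e^{it\Delta}\Phi_0$ with $\Phi_0\in L^2(\R^3;\ell^2)$, and $\|\Phi\|=\|\Phi_0\|$. By $B_R$ we denote a ball of radius $R$ with arbitrary center.

\begin{thm}\label{main}
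For every $f\in\dot H^{1/2}(\R^3)$ the solution to \eqref{nls} is defined on all of $\R$.
\end{thm}

\begin{cor}\label{cor}
Let $f\in H^{1/2}(\R^3)$. Then there are $f_\pm\in H^{1/2}$ such that $\|u(t)-e^{it\Delta}f_\pm\|_{H^{1/2}}\to0$ as $t\to\pm\infty$, and
\begin{equation}\label{nlvv}
\lim_{R\to\infty}\frac1R\int_\R\int_{|x|<R}|\partial_ru|^2\,dxdt=\frac12\left(\|f_+\|^2_{\dot H^{1/2}}+\|f_-\|^2_{\dot H^{1/2}}\right).
\end{equation}
In particular the limit vanishes only if $u=0$.
\end{cor}

\begin{remark}
We do not prove scattering for data of infinite mass. Our bounds depend on $f$, and not only on its norm.
\end{remark}

Both statements rest on the following estimate. It says that a solution of unit energy exchanges almost nothing with the frequency $N$ for a time which is exponentially long in $N$.

\begin{prop}\label{key}
For each dyadic $\eta\le2^{-6}$ there are $\ep_0,N_0,C>0$ with the following property. Let $N\ge N_0$ be dyadic, let $K\le e^{\ep_0N}$, and let $u$ solve \eqref{nls} on $[0,K]$. Assume that, on this interval,
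\begin{equation}\label{hyp}
\begin{gathered}
E(\Pi_Nu)\le1,\qquad N\|h_N\|_2+N^{3/4}\|h_N\|_{12/5}+\|h_N\|_3\le1,\\
\sigma(N,[0,K])\le N^{-1},\qquad\sigma(\eta N,[0,K])\le1.
\end{gathered}
\end{equation}
Then $\sigma(\eta N,[0,K])\le CN^{-1}$.
\end{prop}

\begin{remark}
The exponential is what the critical problem requires. Let $c_M$ be the size of $f$ in $\dot H^{1/2}$ near the frequency $M$. After normalizing the energy below $M$, one has $N\simeq c_M^{-2}$ and $\log K\simeq\log M$. Square summability gives $c_M^2\log M\to0$ along a sequence, and no higher power of the logarithm is available in general.
\end{remark}

\begin{remark}
Lemmas \ref{kato}--\ref{linear} are a version of the method of \cite{SZ}: a directional identity which pairs high frequency mass with low frequency energy, and an induction on frequency. Such identities go back to \cite{PV}. In the form given here, the method gains a power of $N$ each time the frequency is multiplied by a constant, which is far from Proposition \ref{key}. The splitting of Duhamel's integral into recent and distant past is also a known device, see \cite{T2}. The new part of the argument is Section \ref{seckey}.
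\end{remark}

\begin{remark}
In Section \ref{seckey} we decompose $u$ in the \emph{time} frequency $\tau\simeq n^2$. Two resonant waves can raise $n$ only by a factor $\sqrt2$. We measure concentration by the Morrey--Campanato norm $\sup R^{-1/2}\|\cdot\|_{L^2(B_R)}$, familiar from the Helmholtz equation \cite{PeV}. In this norm, two waves of size $m$ produce a wave of size about $m^{3/2}$. The exponential decay comes from $3/2>\sqrt2$.
\end{remark}

Section \ref{secls} contains the estimates for polynomially long times. Proposition \ref{key} is proved in Section \ref{seckey}, Theorem \ref{main} in Section \ref{secmain}, and Corollary \ref{cor} in Section \ref{secapp}.

\section{Some local smoothing estimates}\label{secls}

Besides the Strichartz estimates, including the endpoint $L^2L^6$ \cite{KT}, we use the following known results.

(a) Let $\Sigma_1,\Sigma_2\subset\R^3$ be disjoint compact sets and $1<r\le2$. Free waves with spectra in these sets satisfy
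\begin{equation}\label{bil}
\big\||\Phi_1||\Phi_2|\big\|_{L^r(\R;L^2)}\le C(r,\Sigma_1,\Sigma_2)\|\Phi_1\|\|\Phi_2\|.
\end{equation}
For scalar waves this is a case of Candy's mixed norm version \cite[Theorem 1.2]{Ca} of Tao's bilinear theorem \cite{T1}. The vector valued form follows by Khintchine's inequality.

(b) If $\|p\|_{L^2(B_R)}\le PR$ for all balls, then $\int|g||p|^2\ls P^2\|\nabla g\|_1$ for $g\in L^{3/2}$ \cite{MZ}. Hence
\begin{equation}\label{trace}
\int|g|^4|p|^2\ls P^2\|\nabla g\|_2^4,\qquad\int|g|^3|p|^2\ls P^2\|g\|_4^2\|\nabla g\|_2.
\end{equation}

(c) Each $0\le g\in L^2(\R)$ has a majorant $P$ with $\|P\|_{L^2}\ls\|g\|_{L^2}$ and $\mathcal M(P^{3/2})\ls P^{3/2}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. One may take $P=(\mathcal Mg^{7/4})^{4/7}$ \cite{CR}. We call $P$ a \emph{regular majorant}.

A weight $W$ is \emph{moderate at scale} $r$ if $W(x)\ls\jb{(x-y)/r}^CW(y)$. A multiplier whose derivatives of order $k$ are $O(r^k)$ is then bounded on $L^2(W^{\pm2})$, as one sees by cutting into cubes of side $r$. We use this freely, in $x$ and in $t$.

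Fix an even function $\vartheta\simeq\jb s^{-2}$ on $\R$, with spectrum in $[-1,1]$, $|\vartheta'|\ls\vartheta$ and $\int\vartheta^2=1$. For a unit vector $\omega$ and $\kappa\ge1$ let
$$[g](s)=\int\kappa\,\vartheta^2(\kappa(s-y\cdot\omega))\,g(y)\,dy.$$
Functions of $s$ are regarded as functions of $x$ through $s=x\cdot\omega$. If $g\in\dot H^1$ has spectrum in $|\xi|\ls\kappa$ and $\|\nabla g\|_2\ls1$, then for $\Omega\ge2\kappa$
\begin{equation}\label{bg}
|g|^2\ls\log\Omega\,[|\nabla g|^2]+\Omega^{-1}.
\end{equation}
This is the argument of \cite{BG}. Frequencies whose component orthogonal to $\omega$ is below $\Omega^{-2}$ are handled by Bernstein's inequality from $L^6$. For the others, multiply by $\vartheta$ and use Cauchy--Schwarz on the Fourier side.

We call $b(t,s)\ge0$ \emph{admissible above $\nu$} on $I$ if, for $t_1\in I$ and all $w$ with spectrum in $\{\xi\cdot\omega\ge\nu\}$,
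$$\|w\|_b^2:=\|w\|_{L^\infty L^2}^2+\int_I\!\int b|w|^2\ls\|w(t_1)\|_2^2+\int_I\!\int|w||\LL w|.$$

\begin{lem}\label{kato}
Let $\mathsf e\ge0$ and $\mathsf q$ be integrable in $x$, with $\int\mathsf e\,dx\ls1$. Assume that
$$\int_I\sup_\phi\Big|\int\phi\,(\partial_t\mathsf e+\dv\mathsf q)\,dx\Big|\,dt\ls1,$$
where $\phi$ ranges over functions with $|\phi|\le1$ and spectrum in $|\xi|\le2\kappa$. Assume also that $[2\nu\mathsf e-\omega\cdot\mathsf q]\ge b-\rho(t)$, with $\|\rho\|_{L^1(I)}\ls1$. Then $b$ is admissible above $\nu+\kappa$.
\end{lem}

\noindent{\bf Proof.}
Let $a(t,s)=\int_{-\infty}^s[\mathsf e]$. Then $0\le a\ls1$, and $\partial_ta=-[\omega\cdot\mathsf q]$ up to an error bounded in $L^1_tL^\infty_s$. We have
$$\frac d{dt}\int a|w|^2=\int\partial_ta\,|w|^2+2\int[\mathsf e]\Im(\bar w\,\omega\cdot\nabla w)+2\Im\int a\bar w\,\LL w.$$
The function $\vartheta(\kappa(x\cdot\omega-s))w$ has spectrum in $\xi\cdot\omega\ge\nu$. By Plancherel, the middle term is therefore at least $2\nu\int[\mathsf e]|w|^2$. Integrate in time and use the mass identity for $w$.
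\hfill$\Box$

\vspace{0.1cm}
If $\LL v=F(v)+G$, then
\begin{equation}\label{energy}
\partial_te(v)+\dv q(v)=-2\Re(\bar v_tG).
\end{equation}
Until the end of Section \ref{seckey} we assume \eqref{hyp}. For $1\le L\le N$ it gives
\begin{equation}\label{basic}
\begin{gathered}
E(\Pi_Lu)+L\|h_L\|_2+L^{3/4}\|h_L\|_{12/5}+L^{1/2}\|h_L-h_N\|_3\ls1,\\
\|F(u)-F(\Pi_1u)\|_1\ls1.
\end{gathered}
\end{equation}
With $\ell=\Pi_Lu$ we write $F(\ell+k)=F(\ell)+\cA k+Q(k)$, where $\cA k=2|\ell|^2k+\ell^2\bar k$ and $|Q(k)|\ls|\ell||k|^2+|k|^3$.

\begin{lem}\label{comm}
Let $L\le N/32$, $v=\Pi_{32L}u$ and $G=\LL v-F(v)$. If $|\phi|\le1$ has spectrum in $|\xi|\le2L$, then
$$L\|G\|_{6/5}+\|G\|_2\ls\|h_L\|_6,\qquad\Big|\int\phi\,\bar v_tG\Big|\ls L\|h_L\|_6^2.$$
\end{lem}

\noindent{\bf Proof.}
Put $h=h_L$ and $\Pi=\Pi_{32L}$. Then $G=G_1+G_2$, with $G_1=[\Pi,\cA]h$ and $G_2=\Pi Q(h)-Q(\Pi h)$. By \eqref{basic},
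$$\|\ell\nabla\ell\|_{3/2}\ls1,\qquad\|\ell h^2\|_{6/5}+L^{1/2}\|h^3\|_1\ls L^{-1}\|h\|_6.$$
With Bernstein's inequality this proves the first bound for $G_1$ and for $G_2$. Since $\|\ell h^2\|_2+L\|h^3\|_{6/5}\ls\|h\|_6^2$, we also have $\|G_2\|_2\ls\|h\|_6^2$. As $\|v_t\|_2\ls L+\|h\|_6$, it follows that $\|v_tG_2\|_1\ls L\|h\|_6^2$.

Finally, $G_1$ has spectrum in $|\xi|\ge28L$. In its contribution we may thus replace $iv_t$ by $(1-\Pi_{8L})\Pi(-\Delta h+\cA h+Q(h))$, whose $L^6$ norm is $O(L^2\|h\|_6)$.
\hfill$\Box$

\begin{lem}\label{linear}
There is a dyadic $C_0\ge32$ with the following property. Let $L\le N/32$ and $I\subset[0,K]$, and suppose that $\gamma=L^{-1}\log(2L(1+|I|))$ is small enough. Put $W^2=L^3\jb{Lx}^{-20}*|\ell|^2$.

If $\sigma(L,I)\le L^{-1/2}$, $w$ has spectrum in $|\xi|\ge C_0L$ and $\LL w=WG_1+G_2$, then
\begin{equation}\label{lin}
\begin{split}
\|w\|_{L^\infty L^2\cap L^2L^6}&+\gamma^{-1/2}\|Ww\|_{L^2L^2}\\
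&\ls\|w(\inf I)\|_2+\gamma^{1/2}\|G_1\|_{L^2L^2}+\|G_2\|_{L^2L^{6/5}}.
\end{split}
\end{equation}
If $C_0L\le N/4$, then without any condition on $\sigma(L,I)$,
\begin{equation}\label{rec}
\sigma(C_0L,I)\ls L^{-1}+L^{-1/2}\sigma(L,I).
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Take $v,G$ as in Lemma \ref{comm}, and $\kappa=L$. Since $\|v\|_\infty^2\ls L$, we have $[|v_t|^2]\ls L^2[e(v)]+L\|G\|_2^2$, and so $[|q(v)|]\ls L[e(v)]+\|G\|_2^2$. By Lemma \ref{kato} and \eqref{energy}, $b=L[e(v)]$ is admissible above $C_0L/4$ for every $\omega$. By \eqref{bg}, $W^2\ls\gamma(b+|I|^{-1})$.

Cut $w$ smoothly into six pieces with spectra in the cones $\pm\xi_k\ge|\xi|/2$. We get
\begin{align*}
\|w\|^2_{L^\infty L^2}+\gamma^{-1}\|Ww\|_{L^2L^2}^2\ls\|w(\inf I)\|_2^2&+\|Ww\|_{L^2L^2}\|G_1\|_{L^2L^2}\\
&+\|w\|_{L^2L^6}\|G_2\|_{L^2L^{6/5}}.
\end{align*}
Together with Strichartz, this proves \eqref{lin} when $G_1=0$. The dual of that case, backwards in time, bounds the $L^2L^6$ norm of the high frequency Duhamel integral of $WG_1$ by $\gamma^{1/2}\|G_1\|_{L^2L^2}$. So \eqref{lin} holds in general.

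Now let $w=(\Pi_N-\Pi_{C_0L})u$. We compute as in Lemma \ref{comm}, using $|h_L|^3\ls|h_L-h_N|^3+|h_N|^3$ and estimating $h_N^3$ in $L^1$. This gives
\begin{equation}\label{band}
\LL w=\cA w+G_2,\qquad\|G_2\|_{6/5}\ls L^{-1}\|h_L\|_6.
\end{equation}
As $|\ell|\ls W$, the term $\cA w$ can be absorbed in \eqref{lin}. Thus $\|w\|_{L^2L^6}\ls L^{-1}$ on every interval where $\sigma(L,\cdot)\le L^{-1/2}$. Cutting $I$ into at most $1+L\sigma(L,I)^2$ such intervals gives \eqref{rec}.
\hfill$\Box$

\vspace{0.1cm}
The effect of the datum and of the frequencies near or above $N$ will be measured by
$$p_0(t)=\|h_{N/32}(t)\|_6+\|e^{it\Delta}h_1(0)\|_6,\qquad\|p_0\|_{L^2(0,K)}\ls1.$$

\begin{lem}\label{poly}
For each $A$ there is $A_1$ with the following property. If $[t-N^{A_1},t]\subset[0,K]$ and the $L^2$ norm of $p_0$ on this interval is at most $N^{-A_1}$, then $\|u_M(t)\|_6\le C_AM^{-A}$ for $1\le M\le4N$.
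\end{lem}

\noindent{\bf Proof.}
Since $\|\partial_tu_M\|_6\ls M^3$, it suffices to bound $u_M$ in $L^2L^6$ on $[t-1,t]$. For $M\ge N/8$ this follows from the hypothesis on $p_0$. Otherwise fix a large $k$, let constants depend on $k$, and assume that $M$ is large. For $0\le i\le k$ put
$$L_i=C_0^{i-k}M/4,\qquad I_i=[t-M^{k8^{k-i}},t],\qquad w_i=(\Pi_N-\Pi_{L_i})u.$$
The trivial bound $\sigma(L,I_0)\ls|I_0|^{1/2}$ and finitely many applications of \eqref{rec} give $\sigma(L_i,I_0)\ls M^{-1}$. So \eqref{lin} holds for each $L_i$, with $\gamma\le M^{-2/3}$. Let $W_0$ be the weight for $L_0$, and
$$Y_i=\|w_i\|_{L^2(I_i;L^6)}+\|W_0w_i\|_{L^2(I_i;L^2)}.$$
By \eqref{band}, $Y_1\ls1$. For $i\ge2$, write $w_i$ on $I_i$ by Duhamel's formula from the time $\inf I_{i-1}$, using \eqref{band} with $L=L_{i-1}$. Since $\|\ell-\Pi_{L_0}u\|_3\ls1$, the integral contributes $O(M^{-1/3}Y_{i-1}+N^{-A_1})$ to $Y_i$.

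By \eqref{basic} and the dispersive estimate, the free part is $e^{is\Delta}w_i(0)$ plus a function which is $O(1)$ in $L^2$ and $O(|I_{i-1}|^{-1/2})$ in $L^\infty$. As $\|W_0\|_4\ls1$, it contributes
$$O\big(|I_i|^{1/8}N^{-3A_1/4}+|I_i|^{1/2}|I_{i-1}|^{-1/4}\big)=O(M^{-k}).$$
Hence $Y_k\ls M^{-(k-1)/3}$.
\hfill$\Box$

\section{Proof of Proposition \ref{key}}\label{seckey}

We fix $\ep=10^{-4}$. Exponents denoted by $C$ are absolute. We then choose large constants $C_1$, $A$, $n_0$, $j_0$ in this order, with $j_0^\ep\ge n_0$, and put
$$c=C_1j_0^{-1}\log j_0,\qquad m_j=e^{-cj},\qquad T_j=m_j^{-4.1}.$$
Thus $c$ is small, $m_j\ge j^{-C_1}$ for $3\le j\le j_0$, and $m_j\le j^{-C_1}$ for $j\ge j_0$. Implicit constants may depend on $A$ but, until the final proof of this section, not on $j_0$. Finally $N$ is large, and $K\le e^N$.

Let $z=\Pi_Nu$ on $[0,K]$. Outside this interval we keep the part $\Pi_1z$ of the endpoint value fixed and let the rest evolve freely. Define $G$ by $\LL z=F(z)+G$. At all times
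\begin{equation}\label{alltimes}
E(z)\ls1,\qquad\|\Pi_Lz_t\|_2\ls L^2,\qquad\|(1-\Pi_8)\LL z\|_1\ls1_{[0,K]}.
\end{equation}
On $[0,K]$, Lemma \ref{comm} applies to $G$ with $L=N/32$.

Let $P$ be a regular majorant of $N^{10}(p_0+e^{-N})1_{[0,K]}$. Let $A_1$ be large in terms of $A$. Choose a set $\cB\subset[0,K]$ of at most $N^{2A_1+21}$ points, containing $0$ and $K$, such that $\|P\|_{L^2}\le N^{-A_1}$ between consecutive points. Put $D=N^{(2A_1+22)/\ep}$, so that $N\,\#\cB\le D^\ep$, and
$$\GG_j=\{t\in[0,K]:\operatorname{dist}(t,\cB)\ge DT_j\}.$$
A \emph{$j$-window} is an interval in $\GG_j$ of length at most $T_j$. Note that
\begin{equation}\label{whitney}
\GG_{j+1}\setminus\GG_{j+2}\ \text{ is a union of }O(D\,\#\cB)\text{ intervals of length at most }T_j,
\end{equation}
and that $[0,K]\setminus\GG_{n_0+1}$ has measure $O(D\,\#\cB)$.

We shall often apply convolutions in time. Their kernels decay at least like $|t|^{-4}$, and they act on quantities which are $O(N^C)$ at all times. The distance from $\GG_j$ to the complement of $\GG_{j-1/2}$ is at least a constant times $cDT_j$. So on $\GG_j$ the times outside $\GG_{j-1/2}$ contribute $O(D^{-2}T_j^{-3})$, and we omit these errors. The other times are handled by Minkowski's inequality.

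Put $S_\Omega=\varphi(\tau/\Omega)\Pi_\Omega$.

\begin{lem}\label{base}
For $t\in\GG_0$ and $1\le\Omega\le N^3$ we have $\|(1-S_\Omega)z(t)\|_{L^3\cap L^\infty}\ls\Omega^{-A}$. In particular $\|z(t)\|_\infty\ls1$.
\end{lem}

\noindent{\bf Proof.}
Let $L=\Omega^{1/10}$ and $z'=S_{\Omega/16}z$. Lemma \ref{poly}, with a larger $A$, handles the spatial frequencies above $L$. The rest is $X=(1-\varphi(\tau/\Omega))\Pi_Lz$, and
$$iX_t=(1-\varphi(\tau/\Omega))\Pi_L\big(-\Delta(z-z')+F(z)-F(z')+G\big).$$
Inverting $\partial_t$ gains $\Omega^{-1}$, and $\|F(z)-F(z')\|_2\ls\|z-z'\|_6$. Thus the $L^6$ norm of $(1-S_\Omega)z$ is at most $C\Omega^{-1/2}$ times the supremum of that of $(1-S_{\Omega/16})z$ over nearby times, up to an arbitrarily high negative power of $\Omega$. Iterate finitely many times. Then interpolate with the $L^2$ bound from \eqref{alltimes} and the bound for $\|\nabla z\|_6$ from Lemma \ref{poly}.
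\hfill$\Box$

\vspace{0.1cm}
Let $\chi$ be smooth, supported in $(-1,1)$ and equal to $1$ near $0$, with $\sum_{n\in\mathbf Z}\chi(\cdot-n)=1$. Let $n_*=10N$. For $|n|<n_*$ put $\chi_n(\tau)=\chi(\operatorname{sgn}\tau\sqrt{|\tau|}-n)$, and let $\chi_{-n_*}=1-\sum_{|n|<n_*}\chi_n$. Define
$$z_n=\chi_nz,\qquad H_n=\LL z_n.$$
We call $n$ the \emph{index} and $|n|$ the \emph{level} of $z_n$. For $|n|<n_*$, the kernel of $\chi_n$ is an $L^1$ normalized bump of width $\jb n^{-1}$. The multiplier $\chi_{-n_*}$ is convolution with a measure of mass $O(\log N)$, and this factor will always be harmless. Up to it, $\|z_n\|_{H^1}\ls1$ for $|n|\ge n_0$.

Let $|n|\ge n_0$. Put $r_n=\varphi(\frac23(|D|-n))z_n$ for $n>0$, $r_n=0$ for $n<0$, and $s_n=z_n-r_n$. On the support of $s_n$ we have $|\tau-|\xi|^2|\gtrsim|n|+|\xi|^2/|n|$. Therefore
\begin{equation}\label{ell}
\|s_n\|_2+n^{-2}\|s_n\|_{H^2}\ls|n|^{-1}\big(|n|\jb{nt}^{-10}\big)*_t\|H_n\|_2.
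\end{equation}

For this $n$, put $\la=|n|^\ep$ and $v=v_n=S_\la z$. Then $z=v+y+\sum_{|k|>\la}z_k$, where $y=\sum_{|k|\le\la}z_k-v$. We give $v$ and $y$ the level $0$. Expanding $F(z)$,
\begin{equation}\label{expand}
H_n=\chi_n\big(2|v|^2\tilde z+v^2\bar{\tilde z}+R_n\big),\qquad\tilde z=\sum_{||k|-|n||\le2}z_k.
\end{equation}
Here $R_n$ is $G$ plus the sum of the cubic \emph{products} of the above pieces which contain $v$ at most once and whose temporal spectrum can meet the support of $\chi_n$.

With $z^\natural=\varphi(\tau/|n|)z$, let
$$W_n^2=\big(\la\jb{\la t}^{-20}\jb x^{-20}\big)*\big(|\Pi_1z^\natural|^2+\la^3|\nabla z^\natural|^2\big).$$
This weight is moderate at scale $1/\la$ in $t$ and at scale $1$ in $x$. Moreover $\|W_n\|_{L^6\cap L^\infty}\ls\la^2$, and $|v_k|\ls W_n$ when $|k|\simeq|n|$.

We need three norms which depend only on $|H|$. The first is
$$\|H\|_*=\sup\Big\{\int|H\Psi|:\ \Psi\in\dot H^1,\ \|\nabla\Psi\|_2\le1\Big\}\ls\|H\|_{6/5}.$$
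The second, $\|H\|_\Sigma$, is the supremum of $\int_I\int|H||\Phi|$ over free waves with $\|\Phi\|\le1$ and spectrum in $\Sigma$. With $\Sigma_n=\{||\xi|-|n||\le10\}$, the third is
$$\|H\|_{n,I}=\|H\|_{\Sigma_n}+\|H\|_{L^2L^2}+\big\|\|H\|_*\big\|_{L^2(I)}.$$

\begin{lem}\label{dom}
Let $w=\int_{t_1}^te^{i(t-s)\Delta}a(D)H\,ds$, where $t_1$ is an endpoint of $I$ and $|a|\le1_\Sigma$. If $\|H\|_\Sigma\le1$ and $\|H\|_{L^2L^2}\le B$, then $|w|\le|\Phi|$ on $I$ for a free wave $\Phi$ with spectrum in $\Sigma$ and $\|\Phi\|\ls\log(2+B^2|I|)$.
\end{lem}

\noindent{\bf Proof.}
This is the Rademacher--Menshov argument. Let $\Phi_k$ be the free wave with components $\int_{I'}e^{i(t-s)\Delta}a(D)H\,ds$, where $I'$ runs over the dyadic subintervals of $I$ of generation $k$. By duality $\|\Phi_k\|\le1$, and trivially $\|\Phi_k\|\le B(2^{-k}|I|)^{1/2}$. The binary expansion of $t$ gives $|w|\le\sum_k|\Phi_k|$. By Cauchy--Schwarz, this sum is dominated by a single free wave of norm $\sum_k\|\Phi_k\|$.
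\hfill$\Box$

\vspace{0.1cm}
We shall prove the following statements by induction on $j$, for $n_0\le j\le N$. In them $I$ is any $j$-window, $t\in\GG_j$, and $|n|\ge j$.

\begin{itemize}
\item[(I)$_j$] $\sum_{|n|\ge j}n^2\|W_nz_n\|_{L^2L^2}^2\le1$.
\item[(II)$_j$] $|r_n|\le|\Phi|$ on $I$ for a free wave with spectrum in $\{||\xi|-n|\le3\}$, and $\|\Phi\|+\|s_n\|_{L^2H^2}\le n^2$.
\item[(III)$_j$] $\|R_n\|_{n,I}\le|n|^{-20}$.
\item[(IV)$_j$] $z_n(t)=g+p$, where $\|g\|_{L^2(B_R)}\le m_jR^{1/2}$ and $\|p\|_{L^2(B_R)}\le P(t)R$ for all balls with $R\ge1$. Moreover
$$\|s_n(t)\|_2+n^{-2}\|s_n(t)\|_{H^2}\le|n|^{-1/2}(m_j+P(t)).$$
\end{itemize}

By Lemma \ref{base}, on $\GG_1$ the norm $\|z_n\|_{L^3\cap L^\infty}$, and the $L^{6/5}\cap L^2$ norm of $R_n-G$, are $O(|n|^{C-A})$. Also $\|G\|_{6/5}+\|G\|_2\ls N^{-10}P$. Together with \eqref{ell} and Lemma \ref{dom}, this proves all four statements for $j\le j_0$, because $T_j\le j^{5C_1}$ there. \emph{From now on $j>j_0$, and they are assumed at all earlier stages.}

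The next lemma is a sharp form of the local smoothing estimate: the cutoff may lie within a bounded distance of the frequency of the wave.

\begin{lem}\label{fine}
Let $n_0\le i<j$, let $\nu$ be an integer with $i+4\le\nu\le n_*-5$, and let $1\le\kappa\le\la:=\nu^\ep$. Put
$$U=\sum_{|n|<\nu}z_n,\qquad z^\flat=\varphi(4\tau/\nu^2)z,\qquad\av g=\la\vartheta^2(\la t)*_t[g].$$
There is a constant $C_2$ such that, for every $\omega$,
$$b=\av{\,|\nabla U|^2+\nu^{-2}|U_t|^2+|z|^4+|\LL z|^2+\nu|\nabla z^\flat|^2\,}$$
is admissible above $\nu+C_2\kappa$ on every interval $I\subset\GG_{i+1}$ with $|I|\le2T_i$.
\end{lem}

\noindent{\bf Proof.}
Let $\mathsf e$ and $\mathsf q$ be the convolutions of $|\nabla U|^2+\frac12|z|^4$ and $q(U)$ with $\la\vartheta^2(\la t)$. Then $\int\mathsf e\,dx\ls1$. By \eqref{energy} and its linear analogue, $\partial_t\mathsf e+\dv\mathsf q$ is the convolution of
$$-2\Re(\bar z_tG)+2\Re(\bar z_t\LL z-\bar U_t\LL U).$$
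The first term is acceptable for Lemma \ref{kato}, by Lemma \ref{comm}. The convolution kills time frequencies above $2\la$. So in the second term only the products $\partial_t\bar z_nH_k$ with $|n|,|k|\ge\nu-2$ and $||n|-|k||\le2$ survive.

We bound these in $L^1_{t,x}$ using \eqref{expand}. The terms linear in $\tilde z$ have a bounded sum by (I)$_i$, since $\partial_t$ costs $n^2$. The terms $R_k$ contribute $O(\sum|n|^{4-20})$ by (II)$_i$ and (III)$_i$. For the last index $n=-n_*$, use instead $\|\partial_tz_n\|_{L^2L^2}\ls\|H_n\|_{L^2L^2}$ and the bound $\|H_k\|_{L^2L^2}\ls|k|^{2\ep-1}$, which follows from (I)$_i$ and (III)$_i$.

It remains to bound the flux. Fix $(t,s)$ and write $\av g(t,s)=\iint\theta^2g$. With norms in $L^2(\R^4)$, put
$$X=\|\theta\nabla U\|,\qquad X_\flat=\|\theta\nabla z^\flat\|,\qquad Y=\|\theta U_t\|,\qquad Z=\|\theta z^2\|.$$
Since $\|z\|_\infty\ls1$ on $\GG_0$, we have $\|\theta\LL U\|\ls\|\theta\LL z\|\ls Z+\rho(t)^{1/2}$. Here $\rho$ comes from $G$, and $\|\rho\|_{L^1(I)}\le1$. Pair $iU_t=-\Delta U+\LL U$ with $\theta^2iU_t$ and integrate by parts:
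$$Y^2=\big\langle i\partial_t(\theta\nabla U),\theta\nabla U\big\rangle+O\big(Y(\kappa X+Z+\rho^{1/2})\big).$$
The temporal spectrum of $\theta\nabla U$ lies in $|\tau|\le\nu^2+\la$. Commuting $\theta$ with $\varphi(4\tau/\nu^2)$ costs $O(\la\nu^{-2}X)$. So by Plancherel the bracket is at most $(\nu^2+C\la)X^2-\frac14\nu^2X_\flat^2$. It follows that $Y\ls\nu X+Z+\rho^{1/2}$, and then that
$$|\av{\omega\cdot q(U)}|\le\nu X^2+\nu^{-1}Y^2\le(2\nu+C\kappa)X^2-\tfrac14\nu X_\flat^2+C(Z^2+\rho).$$
Hence $[2(\nu+C\kappa)\mathsf e-\omega\cdot\mathsf q]\ge C^{-1}b-C\rho$ for a large $C$, and Lemma \ref{kato} applies.
\hfill$\Box$

\begin{lem}\label{one}
Statements {\rm(I)}$_j$ and {\rm(II)}$_j$ hold. Moreover $\|v_n\Phi\|_{L^2L^2}\ls\|\Phi\|$ on $j$-windows, for $|n|\ge j$ and free waves with spectrum in $\Sigma_n$.
\end{lem}

\noindent{\bf Proof.}
Apply Lemma \ref{fine} with $\kappa=1$, $\nu=|n|-C_2-20$ and $i=j-C_2-24$, taking $C_2$ to be an integer. Since $c$ is small, $T_j\le2T_i$. By \eqref{bg}, for every $\omega$,
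$$W_n^2\ls\gamma_n(b+T_j^{-1}),\qquad\gamma_n=|n|^{-1}\big(\log(|n|T_j)+\la^3\big)\ls cj|n|^{-1}+|n|^{-1/2}.$$
Let $w$ have spectrum in $\Sigma_n$. Cut it smoothly into pieces with spectra in cubes of unit size, and for each piece let $\omega$ point to the center of its cube. The pieces are almost orthogonal in $L^2(W_n^{\pm2})$, because $W_n$ is moderate at unit scale. Summing the admissibility estimates,
\begin{equation}\label{shell}
\|W_nw\|_{L^2L^2}\ls\gamma_n^{1/2}\|w(t_1)\|_2+\gamma_n\|W_n^{-1}\LL w\|_{L^2L^2}.
\end{equation}
This proves the last assertion.

Let $\beta_n$ be the supremum over $i$-windows of $\sum_{||k|-|n||\le2}\|W_kz_k\|_{L^2L^2}$. By (I)$_i$, $\beta_n\ls|n|^{-1}$. By \eqref{expand}, \eqref{shell} and (III)$_i$ we get $\|H_n\|_{\Sigma_n}+\|H_n\|_{L^2L^2}\ls1$. So (II)$_j$ follows from Lemma \ref{dom} and \eqref{ell}.

For (I)$_j$, apply \eqref{shell} to the part of $r_n$ produced by $r_n(t_1)$ and by the linear terms in \eqref{expand}. By Lemma \ref{dom}, the part produced by $R_n$ is dominated by a free wave of norm $O(|n|^{-10})$. Use \eqref{ell} for $s_n$. Summing in $n$ before applying Minkowski's inequality in time, and using (I)$_i$, we find
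$$\sum_{|n|\ge j}n^2\|W_nz_n\|_{L^2L^2}^2\ls\sum_{n\ge j}\gamma_nn^2\|r_n(t_1)\|_2^2+\sup_{|n|\ge j}\big(\gamma_n^2+|n|^{-1}\big).$$
The $r_n$ have finitely overlapping spectra, so $\sum n^2\|r_n(t_1)\|_2^2\ls1$ over each dyadic range of $n$. The right hand side is thus $O(c+j^{-1/2})$, which is less than $1$.
\hfill$\Box$

\vspace{0.1cm}
We turn to the products in $R_n$, $|n|\ge j$. Ignoring conjugation, we label the factors $f_0,f_1,f_2$, with the level of $f_1$ at most that of $f_2$. Let $k_1\le k_2$ be these two levels, truncated at $j$. We allow two kinds of labeling.
\begin{itemize}
\item[(i)] $f_0$ has the smallest level, and $f_0=v$ if $v$ occurs. We put $k_0=0$.
\item[(ii)] All levels lie in $(0,j)$, and $f_0$ has negative index. We let $k_0$ be its level.
\end{itemize}

\begin{lem}\label{label}
Each product has a labeling with
\begin{equation}\label{lab1}
j\le k_0+(k_1^2+k_2^2)^{1/2}+C,
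\end{equation}
and a labeling with
\begin{equation}\label{lab2}
2.1(j-k_2)\le k_0+k_1+C,\qquad j\le\big(k_2^2+2\max(k_0,k_1)^2\big)^{1/2}+C.
\end{equation}
\end{lem}

\noindent{\bf Proof.}
Time frequencies combine as $\tau_1-\tau_2+\tau_3$. If some level is $0$ or at least $j$, or if all indices are positive, then (i) satisfies \eqref{lab1}, and hence \eqref{lab2}.

Otherwise (ii) is available. Let the levels be proportional to $1\ge x\ge x'$. In these units $j\le s:=(1+x^2+x'^2)^{1/2}$, up to a bounded additive error. So any labeling (ii) satisfies \eqref{lab1}, and every labeling satisfies the second part of \eqref{lab2}.

If one of the two smaller levels has negative index, take that factor as $f_0$ and use $2.1(s-1)\le x+x'$. If not, one of (i) and (ii) works, because
$$2.1\,s\le\max(2.1+x,\ 1+x'+2.1x).$$
By convexity, both inequalities need only be checked at the points $(0,0)$, $(1,0)$, $(1,1)$ and $(\frac{11}{21},\frac{11}{21})$.
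\hfill$\Box$

\vspace{0.1cm}
Let $\Lambda$ be the larger of $\la$ and the level of $f_1$, and put $\mu=\min(m_{k_1},\Lambda^{-A})$. All three levels and $|n|$ are at most $\Lambda^C$, so at most $\Lambda^C$ products have a given $\Lambda$. We write $X\lsa Y$ for $X\le\Lambda^CY$. Thus a gain $\Lambda^{-A/C}$ suffices to sum over all products with any fixed negative power of $n$ to spare.

Let $t\in\GG_{j-1}$. By (IV), Bernstein's inequality and $H^2\subset L^\infty$, we can split $|f_i|=g_i+p_i$ for $i=1,2$, so that for all $R>0$
\begin{equation}\label{gp}
\|g_i\|_\infty+R^{-1/2}\|g_i\|_{L^2(B_R)}\lsa m_{k_i},\qquad\|p_i\|_\infty+R^{-1}\|p_i\|_{L^2(B_R)}\lsa P(t).
\end{equation}
For a factor $y$ we take $p_i=0$. By Lemma \ref{base}, $\|f_i\|_{L^3\cap L^\infty}\lsa\Lambda^{-A}$. So $m_{k_1}$ can be replaced by $\mu$ in \eqref{gp}. Also $\|f_i\|_2\lsa1$, whence $\|g_1\|_3\lsa\mu^{1/3}$.

In case (ii) we split $f_0$ into two multiples of itself, of sizes $\lsa m_{k_0}$ and $\lsa P(t)$ in $H^2$, and we rename the first one $f_0$. In both cases $\|\nabla f_0\|_2+\|f_0\|_{L^4\cap L^\infty}\lsa m_{k_0}$. We call a \emph{$p$-term} any part of a product which contains a factor of size $P(t)$.

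We shall use the following Hardy inequality. If $\|g\|_2\le1$ and $\|g\|_\infty+\sup_R R^{-1/2}\|g\|_{L^2(B_R)}\le m$, then
\begin{equation}\label{hardy}
\|\Psi g\|_2\ls m\log^{1/2}(2+1/m)\,\|\nabla\Psi\|_2.
\end{equation}
Indeed, Bernstein's inequality on cubes of side $1/M$ gives $\|\Psi_Mg\|_2\ls\min(m,M^{1/2})\|\nabla\Psi_M\|_2$ for the dyadic pieces with $M\le1$. Sum by Cauchy--Schwarz, and use $\|g\|_\infty$ for the higher frequencies.

\begin{lem}\label{prod}
Let $I\subset\GG_{j-1}$, and let $\Phi$ be a free wave with $\|\Phi\|\le1$ and spectrum in $0.99|n|\le|\xi|\le2|n|$.

{\rm(a)} Each $p$-term $H$ satisfies $\|H\|_*+\|H\|_2\lsa\Lambda^{-A/6}P(t)$.

{\rm(b)} If $f_i$ has level $k\in(0,0.98j]$ and $|I|\le T_k$, then $\|f_i\Phi\|_{L^1L^2}\lsa T_k^\ep$.

{\rm(c)} Let $H=|f_0|g_1|f_2|$ and $\mathcal J=1+|I|/T_{k_2}$. Then
\begin{gather}
\|H\|_{L^2L^2}+\big\|\|H\|_*\big\|_{L^2(I)}\lsa m_{k_0}\,\mu\,\mathcal J^{1/2},\qquad\iint H|\Phi|\lsa m_{k_0}\,\mu^{1/3}\mathcal J^{1/2},\label{c1}\\
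\iint H|\Phi|\lsa m_{k_0}m_{k_1}T_{k_2}^\ep\,\mathcal J^{1/2}\qquad\text{if }k_2\le0.98j.\label{c2}
\end{gather}
\end{lem}

\noindent{\bf Proof.}
(a) Write $H\le|f|\,p\,|a|$, where $p$ has size $P(t)$ and $a$ is $f_1$ or $f_2$. Then $\|H\|_2\le\|f\|_6\|p\|_\infty\|a\|_3$. Moreover
$$\int H|\Psi|\le\Big(\int|\Psi|^4p^2\Big)^{\frac14}\Big(\int|f|^3p^2\Big)^{\frac14}\Big(\int|f|^3|a|^2\Big)^{\frac1{12}}\|a\|_2^{\frac56}.$$
Apply \eqref{trace}, noting that $\|a\|_{L^2(B_R)}\ls R\|a\|_6$.

(b) For the part $r$ of $f_i$, use (II), \eqref{bil} rescaled by $|n|$ with $1/r=1-\ep$, and H\"older's inequality in time. The part $s$ gives at most $\|s\|_{L^2L^3}\|\Phi\|_{L^2L^6}$.

(c) Cut $I$ into at most $\mathcal J$ intervals $I_l$ of length $T_{k_2}$, the last one possibly shorter. On each of them $\|f_0f_2\|_{L^2L^2}\lsa m_{k_0}$. If $f_0\ne v$, this follows from its $L^3$ norm and (II). If $f_0=v$, use (I) as well, since any two of the functions $v_k$ differ by $O(1)$ in $L^3$. Now \eqref{c1} follows from \eqref{gp}, \eqref{hardy} and $\|g_1\Phi\|_{L^2L^2}\ls\|g_1\|_{L^\infty L^3}$.

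For \eqref{c2}, let $a(D)$ be a smooth cutoff to $0.988|n|\le|\xi|\le3|n|$, equal to $1$ on the spectrum of $\Phi$. Then
$$\iint H|\Phi|\le\Big\|\sum_l\phi_l\Big\|,\qquad\phi_l=\int_{I_l}e^{-is\Delta}a(D)\big(H\Phi/|\Phi|\big)\,ds.$$
By \eqref{hardy}, $\|f_0g_1\|_2\lsa m_{k_0}m_{k_1}$. Part (b) holds equally for this wider annulus, so $\|\phi_l\|\lsa m_{k_0}m_{k_1}T_{k_2}^\ep$. By the dispersive estimate,
$$\sum_{|l-l'|\ge2}|\langle\phi_l,\phi_{l'}\rangle|\ls T_{k_2}^{-1/2}\|H\|_{L^2L^1}^2\lsa T_{k_2}^{-1/2}m_{k_0}^2\,\mathcal J.$$
Since $T_{k_2}^{-1/4}\le m_{k_1}$, this proves \eqref{c2}.
\hfill$\Box$

\begin{lem}\label{three}
Statement {\rm(III)}$_j$ holds.
\end{lem}

\noindent{\bf Proof.}
The term $G$ and the $p$-terms contribute at most $N^C\|P\|_{L^2(I)}\le N^{C-A_1}$. For the norm $\|\cdot\|_{\Sigma_n}$ of a $p$-term, pair the factor $f$ with $\Phi$, using Lemma \ref{one} if $f=v$ and Strichartz otherwise.

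For the other terms, label as in \eqref{lab2} and note that $\mathcal J^{1/2}\ls e^{2.05c(j-k_2)}$. If $k_2\le0.98j$, then $\Lambda\le2j$. The first bound in \eqref{c1}, and \eqref{c2}, give a gain
$$e^{-0.05c(j-k_2)}T_j^\ep\le m_j^{0.0005}\le j^{-0.0005C_1}.$$
If $k_2>0.98j$, the second part of \eqref{lab2} gives $j-k_2\le\frac17\max(k_0,k_1)+C$. Then $m_{k_0}\mu^{0.3}\mathcal J^{1/2}\ls1$, and \eqref{c1} gives a gain $\Lambda^{-A/30}$.
\hfill$\Box$

\begin{lem}\label{four}
Statement {\rm(IV)}$_j$ holds.
\end{lem}

\noindent{\bf Proof.}
Put $m=m_j$. If $|n|^{-A/2}\le m$, the claim follows as for $j\le j_0$. So we may assume that all the powers $|n|^C$ below are at most $m^{-\ep}$. We label the products as in \eqref{lab1}. The symbol $o(1)$ refers to $j_0\to\infty$.

\vspace{0.1cm}
\emph{Step 1: the part $s_n$.}
By (IV)$_{j-2}$ on unit balls, $\|v^2\tilde z\|_2\ls\la^C(m+P)$. By \eqref{hardy} and \eqref{lab1},
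$$\|f_0g_1g_2\|_2\lsa m_{k_0}\,\mu\, m_{k_2}\ls\mu^{1/2}m.$$
With Lemma \ref{prod}(a) this gives $\|H_n\|_2\ls\la^C(m+P)$. The bound for $s_n$ now follows from \eqref{ell}. This finishes the case $n<0$, so let $n>0$.

Take a smooth partition of unity near the sphere $|\xi|=n$, consisting of $O(1)$ multipliers $\Gamma$ supported in balls of radius $n/1000$ centered on the sphere. It remains to decompose $w=\Gamma z_n$ at a time $t_0\in\GG_j$.

\vspace{0.1cm}
\emph{Step 2: test functions.}
Let $\tilde\Gamma$ be a real smooth cutoff to the concentric ball of radius $n/200$, equal to $1$ on the ball of radius $n/400$. Let $\omega$ point to the center, and put $V=|v|^2$. Then
\begin{equation}\label{weq}
\LL w-2\tilde\Gamma V\tilde\Gamma w=2[\Gamma\chi_n,V]\tilde z+\Gamma\chi_n(v^2\bar{\tilde z})+\Gamma\chi_nR_n.
\end{equation}
Put $i=\lfloor0.985j\rfloor$, $T=T_i$, $I=[t_0-T,t_0]$ and $d=t_0-t$. Let $\psi_0$ be a unit vector of $L^2$ supported in a ball $B_R$ with center $x_0$ and $R\ge1$. Define $\psi$ by $\psi(t_0)=\tilde\Gamma\psi_0$ and
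$$\LL\psi=2\tilde\Gamma V\tilde\Gamma\psi\ \text{ on }I,\qquad\LL\psi=0\ \text{ for }t<t_0-T.$$

Duhamel's formula for \eqref{weq} on $I$ writes $w(t_0)$ as a sum of functions which do not depend on $\psi_0$. We cut each source in proportion to the majorants found below. It then suffices to show that, for some of these functions, the pairings with $\psi_0$ add up to $o(1)mR^{1/2}$, and that for the others they add up to $o(1)P(t_0)R$.

Take $b$ from Lemma \ref{fine}, with $\nu=\lfloor0.987n\rfloor$ and $\kappa=\nu^\ep\simeq\la$. It is admissible above $0.99n$. Let $g^*=\sup_{t',x'}\jb{\la(t',x')}^{-10}|g(\cdot-t',\cdot-x')|$. The space-time spectrum of $v$ has size $\la$. So by \eqref{bg}, with $\gamma=n^{-1}\log(nT)\ls c+n^{-1/2}$,
\begin{equation}\label{star}
(v^*)^2\ls\gamma(b+T^{-1}),\qquad\int_{x\cdot\omega=s}((\nabla v)^*)^2\ls b/n.
\end{equation}
Using also $iv_t=-\Delta v+S_\la\LL z$, we see that both $a=(\nabla_{t,x}v)^*$ and $a=(v^*)^2$ satisfy
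\begin{equation}\label{slice}
\sup_{x\cdot\omega=s}a^2+\int_{x\cdot\omega=s}a^2\ls\la^Cb.
\end{equation}
Since $\gamma$ is small, admissibility and \eqref{star} give $\|\psi\|_b\ls1$.

The operator $J=x-x_0-2id\nabla$ commutes with $\LL$, and $2d\,|\nabla|\psi||\le|J\psi|$. Apply the two dimensional logarithmic inequality of \cite{BG} to $|\psi|$. For $d\le2T^2$ it gives
\begin{equation}\label{plane}
d^2\sup_{x\cdot\omega=s}|\psi|^2\ls\log(nT)\int_{x\cdot\omega=s}|J\psi|^2+(nT)^{-10}.
\end{equation}
The commutator of $J$ with $\tilde\Gamma V\tilde\Gamma$ is $-2id\,\tilde\Gamma(\nabla V)\tilde\Gamma$, plus terms containing $[x,\tilde\Gamma]=O(n^{-1})$. By \eqref{star} and \eqref{plane},
$$\|J\psi\|_b\ls R+\gamma\|J\psi\|_b+\gamma^{1/2}\|d\,(\nabla v)^*\psi\|_{L^2L^2}\ls R+\gamma\|J\psi\|_b.$$
Hence $\|J\psi\|_b\ls R$ on $I$. By Lemma \ref{dom}, $\psi$ and $R^{-1}J\psi$ are dominated on $I$ by free waves of norm $O(n)$. For all $t\le t_0$,
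\begin{equation}\label{decay}
\|\nabla|\psi|\|_2\ls\min(n,R/d),\qquad\|\psi\|_\infty\ls d^{-1}R^{1/2}\|J\psi\|_6^{1/2}.
\end{equation}
We cut $I$ into dyadic blocks $\jb d\simeq T'$.

\vspace{0.1cm}
\emph{Step 3: the linear terms.}
Let $a$ satisfy \eqref{slice}. Then $\|a\psi\|_{L^2L^2}\ls\la^C$, and by \eqref{plane}, $\|d\,a\psi\|_{L^2L^2}\ls\la^Cn^{1/2}R$. Summing over the blocks,
\begin{equation}\label{apsi}
\|a\psi\|_{L^1L^2}\ls\la^C\sum_{T'}\min\big(T'^{1/2},n^{1/2}RT'^{-1/2}\big)\ls\la^Cn^{1/4}R^{1/2}.
\end{equation}

The commutator in \eqref{weq} is bounded by $n^{-1}(\nabla_{t,x}v)^*v^*$ times an average of $|\tilde z|$ at scale $1/n$. This average is $O(1)$ in $L^2$, and splits as $g+p$ with the bounds of (IV)$_{j-2}$, up to constants. Only negative indices contribute to the second term of \eqref{weq}. So that term is bounded by $(v^*)^2(g'+p')$, with $\|g'\|_2\ls n^{-1/2}m$ and $\|p'\|_2\ls n^{-1/2}P$.

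At the cost of $\la^C$ we may replace $g$, $p$, and when convenient $\psi$, by their local averages $g^\sharp=(\jb x^{-20}*|g|^2)^{1/2}$, and so on. Then \eqref{hardy} gives $\|v^*g\|_2\ls\la^Cn^{1/2}m$. By \eqref{apsi}, $g$ and $g'$ contribute $O(\la^Cn^{-1/4}mR^{1/2})$.

Put $k(t)=\|\psi^\sharp\|_\infty^{1/3}\|\nabla\psi^\sharp\|_2^{2/3}$. By \eqref{trace},
$$\|\psi^\sharp v^*p^\sharp\|_2\le\|(\psi^\sharp)^3p^\sharp\|_2^{1/3}\|(v^*)^{3/2}p^\sharp\|_2^{2/3}\ls\la^Ck(t)P(t).$$
Also $\|\psi^\sharp\|_9\ls k(t)$. So $p$ and $p'$ contribute $O(\la^Cn^{-1/2}\int_IkP)$. By \eqref{decay},
$$k(t)\ls R\jb d^{-1}\min\big(1,\|R^{-1}J\psi\|_6^{1/6}\big).$$
By H\"older's inequality and the regularity of $P$,
$$\int_IkP\ls RP(t_0)\sum_{T'}\min\big(1,(n^2/T')^{1/12}\big)\ls RP(t_0)\log n.$$
Both contributions are acceptable.

\vspace{0.1cm}
\emph{Step 4: the term $R_n$.}
The operator $\Gamma\chi_n$ is an average of translations, under which the estimates below are stable, so we ignore it. By Lemma \ref{prod}(a), \eqref{decay} and $\log T\ls n$, the $p$-terms and $G$ contribute $o(1)P(t_0)R$.

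Let $X$ be the integral of $|\psi f_0|g_1g_2$ over a block $\jb d\simeq T'$, divided by $m_{k_0}$. By \eqref{hardy}, $\|f_0g_2\|_2\lsa m_{k_0}m_{k_2}$. We pair this with bounds for $g_1\psi$. From \eqref{hardy} and \eqref{decay}, and from Strichartz,
\begin{equation}\label{x1}
X\lsa m_{k_2}\mu R,\qquad X\lsa m_{k_2}\mu^{1/3}T'^{1/2}.
\end{equation}
If $k_1<0.98j$, then $f_1$ is obtained from $\nabla_{t,x}U$ by a bounded multiplier. By the trace inequality in $s$ and Bernstein's inequality in $t$, we get $\int_{x\cdot\omega=s}|f_1|^2\lsa b$. So \eqref{plane} gives
\begin{equation}\label{x2}
X\lsa m_{k_2}RT'^{-1/2}.
\end{equation}
We bound $X^2$ by multiplying two of the available estimates.

\emph{Case 1: $k_1\ge0.98j$.} By \eqref{x1} and \eqref{c1},
$$X^2\lsa Rm_{k_2}\mu^{4/3}(1+T/T_{k_2})^{1/2}\ls Rm^2\mu^{1/10}.$$

\emph{Case 2: $k_1<0.98j$, and $k_1\le0.3k_2$ or $k_2>0.98j$.} By \eqref{x1} and \eqref{x2},
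\begin{equation}\label{x3}
X\lsa R^{1/2}m_{k_2}\mu^{1/6}.
\end{equation}
In this case $j\le k_0+k_2+0.16k_1+C$. So $m_{k_0}X\lsa R^{1/2}m\mu^{1/200}$.

\emph{Case 3: $0.3k_2<k_1\le k_2\le0.98j$.} By Lemma \ref{prod}(b) for $f_1$, and by \eqref{c2},
$$X\lsa T_{k_2}^\ep\,m_{k_2}(1+T'/T_{k_1}),\qquad X\lsa T_{k_2}^\ep\,m_{k_1}(1+T'/T_{k_2})^{1/2}.$$
For $T'\le T_{k_1}$, multiply the first of these by the first bound in \eqref{x1}. For $T_{k_1}\le T'\le T_{k_2}$, multiply their geometric mean by \eqref{x2}. For $T'\ge T_{k_2}$, multiply the second by \eqref{x2}. This gives
$$X^2\lsa RT_{k_2}^\ep\max\Big(m_{k_2}^2m_{k_1},\ m_{k_2}^{3/2}m_{k_1}^{1/2}T_{k_1}^{-1/2},\ m_{k_2}m_{k_1}T_{k_2}^{-1/2}\Big)\le Rm_{k_2}^2m_{k_1}^{0.86}.$$
A weighted geometric mean with \eqref{x3} yields $X\lsa R^{1/2}m_{k_2}m_{k_1}^{0.42}\mu^{1/600}$. Since $(k_1^2+k_2^2)^{1/2}\le k_2+0.42k_1$, we obtain $m_{k_0}X\lsa R^{1/2}m\mu^{1/600}$.

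There are $O(n)$ blocks. So in all three cases the sum over blocks and products is $o(1)mR^{1/2}$.

\vspace{0.1cm}
\emph{Step 5: the distant past.}
It remains to estimate
$$\langle w,\psi\rangle(t_0-T)=\langle w^\circ,\psi\rangle(t_0-T)-i\int_{-\infty}^{t_0-T}\langle\Gamma H_n,\psi\rangle\,dt,\qquad w^\circ=\Gamma\chi_ne^{it\Delta}z(0).$$
The first pairing may be evaluated at time $t_0$ on $\psi^\circ=e^{iT\Delta}\psi(t_0-T)$, which satisfies $\||x-x_0|\psi^\circ\|_2\ls R$. On $|x-x_0|\le e^N$ this function is $O(NR)$ in $L^{6/5}$, and elsewhere it is $O(e^{-N}R)$ in $L^2$. So the first pairing is $O(N^{-5}P(t_0)R)$.

The integral is $O(1)$, being a difference of two bounded pairings. We claim that it is also $O(m^{2.01}R)$. Then it is $O(m^{1.005}R^{1/2})$, and the proof is complete.

The times $d\ge T^2$ contribute $O(RT^{-1/2})$, by \eqref{alltimes}, \eqref{decay} and Strichartz for $J\psi$. Next let $T\le T'\le T^2$ be dyadic. Let $I'\subset\GG_{i'+1}$ be an interval on which $d\simeq T'$, with $n_0\le i'\le i$ and $|I'|\le T_{i'}$. By Lemma \ref{fine}, $\|J\psi\|_b\ls R$ on $I'$. For the linear terms of \eqref{expand} use \eqref{slice} and \eqref{plane} with $a=(v^*)^2$. For $R_n$ use (III)$_{i'}$ and \eqref{decay}. We get
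$$\int_{I'}|\langle\Gamma H_n,\psi\rangle|\,dt\ls n^CR\,|I'|^{1/2}/T'.$$
This also holds on any interval of length at most $1$, since $\|\Gamma H_n\|_{6/5}\ls n^C$ by \eqref{alltimes}. The times $t<-1$ are dealt with by the rapid decay of $\Gamma H_n$ there.

If the block $d\simeq T'$ is covered by $\mathcal N$ such intervals, it contributes $O(n^CR(\mathcal N/T')^{1/2})$. For $T'\le DT$ the block lies in $\GG_{i+1}$, and $\mathcal N\ls T'/T$. Otherwise $D\le T$, and by \eqref{whitney},
$$\mathcal N\ls T'/T+ND\,\#\cB\ls T^\ep\,T'/T.$$
The total is $O(n^CRT^{\ep-1/2})$. Since $T^{-1/2}\ls m^{2.019}$, the claim follows.
\hfill$\Box$

\vspace{0.1cm}
\noindent{\bf Proof of Proposition \ref{key}.}
The induction is complete, and $c$ is now an absolute constant. Let $L\le N/32$ be a large dyadic number with $\log K\le c_2L$, where $c_2$ is a small absolute constant. Then $\GG_L$ is empty.

On $\GG_j\setminus\GG_{j+1}$, use (IV) for the levels up to $j$, and use (II)$_j$ and \eqref{whitney} for the higher ones. Outside $\GG_{n_0+1}$ use trivial bounds. We obtain $\Theta\in L^2(0,K)$ with $\|\Theta\|_{L^2}\le N^C$ and
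\begin{equation}\label{time}
\|z_n(t)\|_\infty\le|n|^Ce^{-c|n|}+\Theta(t)\quad(|n|\ge n_0),\qquad\sum_{|n|\ge L-1}\|z_n\|_{L^2L^6}\le N^C.
\end{equation}

We pass from the time frequency to the space frequency. Let $\square_k$, $k\in\mathbf Z^3$, be a smooth partition of unity adapted to the unit cubes in $\xi$. Let $\tilde\Theta$ be a regular majorant of $N^{20}(\Theta+P+1_{[0,K]\setminus\GG_0})$. For $\beta\ge0$, let $B(\beta)$ be the best constant in
$$\|\square_kz(t)\|_\infty\le B(\beta)\jb k^{-4}\,\mathsf w_k(t),\qquad\mathsf w_k=\min\big(1,e^{-\beta|k|}+\tilde\Theta\big),\qquad t\in\GG_0.$$
It is continuous in $\beta$, and $B(0)\ls1$ by Lemma \ref{base}.

Let $|k|\ge k_*$, with $k_*$ a large constant, and let $\beta\le\min(1/k_*,c/20)$. By \eqref{time}, the part of $\square_kz$ with $|\tau|\ge|k|^2/8$ is at most $\jb k^{-4}(e^{-\beta|k|}+\tilde\Theta)$. On the remaining part, $\LL^{-1}$ gains $|k|^{-2}$. Moreover $\mathsf w_{k_1}\mathsf w_{k_2}\mathsf w_{k_3}\ls\mathsf w_k$ when $k=k_1-k_2+k_3+O(1)$. Where $\mathsf w_k=1$, and for $|k|<k_*$, we use the bound $B(0)$. Hence
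$$B(\beta)\le\max\big(3B(0),\ 2+Ck_*^{-2}B(\beta)^3\big).$$
By continuity, $B(\beta)\ls1$ for some absolute $\beta>0$. If $c_2$ is small, it follows that $\|(1-\Pi_L)z\|_{L^2L^\infty}\le N^C$ on $[0,K]$.

By \eqref{time}, the part of $(1-\Pi_{8L})z$ with $|\tau|\ge L^2$ is $O(N^C)$ in $L^2L^6$. On the remaining part $\LL$ is invertible, and
$$\|(1-\Pi_{8L})F(z)\|_2\ls\|z\|_4^2\,\|(1-\Pi_L)z\|_\infty.$$
Therefore $\sigma(8L,[0,K])\le N^{C_3}$, with $C_3$ an absolute integer.

Finally, choose $L$ with $8LC_0^{2C_3+2}=\eta N$, and then $\ep_0$ small. Applying \eqref{rec} $2C_3+2$ times gives $\sigma(\eta N,[0,K])\ls N^{-1}$.
\hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{secmain}

By time reversal it suffices to consider $t\ge0$. Let $f\ne0$, and define the frequency envelope
$$c_M=\sum_{M'}\min(M/M',M'/M)^{1/8}\,M'^{1/2}\|f_{M'}\|_2.$$
Then $\sum c_M^2\ls\|f\|_{\dot H^{1/2}}^2$, and $c_M\gtrsim_fM^{-1/8}$ for $M\ge1$. So there are arbitrarily large dyadic $M_0$ for which $c_{M_0}^2\log M_0$ is arbitrarily small. We show that the solution exists on $[0,M_0^2]$ for these $M_0$.

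Fix a small $\delta>0$, depending on $\|f\|_{\dot H^{1/2}}$. Choose a dyadic $N$ with $\delta\le c_{M_0}^2N<2\delta$, and rescale so that the frequency $M_0$ becomes $N$. We keep the notation $u,f,c_M$. The time interval becomes $[0,K]$, with $K\le M_0^4$. Along the sequence,
$$N\to\infty,\qquad\frac{\log K}N\to0,\qquad\sum_{M>N}c_M^2\to0,\qquad c_N^2\simeq\frac\delta N.$$
Also $\|\nabla\Pi_Nf\|_2^2\ls\delta$ and $\|\Pi_Nf\|_4^4\ls\delta\|f\|_3^2$. Thus $E(\Pi_Nf)\le1/2$.

Put $\eta=1/(2C_0)$. Assume that \eqref{hyp} and $\|h_N\|_3^2\le\delta$ hold on an interval $[0,t_1]\subset[0,K]$ of existence. This is true for small $t_1$, and all the quantities involved depend continuously on $t_1$. We show that the bounds improve.

Proposition \ref{key} gives $\sigma(\eta N,[0,t_1])\ls N^{-1}$. By \eqref{energy} and Lemma \ref{comm} with $\phi=1$, we get $E(\Pi_Nu)\le1/2+O(N^{-1})$.

Next take $L=\eta N$, $h=h_L$ and $M>N$. Let $\Delta_M=\Pi_M-\Pi_{M/2}$. Then
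$$\LL u_M=\cA u_M+[\Delta_M,\cA]h+\Delta_M\big(Q(h)-Q(h-h_{M/16})\big).$$
In $L^{6/5}$ the last two terms are bounded by
$$C\big(N^{-1}+\|\ell\|_6\|h\|_2+\|h\|_3^2\big)\|h_{M/16}\|_6\ls\delta\|h_{M/16}\|_6.$$
By \eqref{lin}, the norms $X_M=\|u_M\|_{L^\infty L^2\cap L^2L^6}$ satisfy
$$X_M\ls c_MM^{-1/2}+\delta\sum_{M'>\max(N,M/16)}X_{M'}+\delta N^{-1}1_{M<16N}.$$
The last term is dominated by the first. By the local theory $M^{1/2}X_M$ is bounded. So we can absorb the sum in $\sup_MM^{1/2}X_M/(c_M+\epsilon)$, and then let $\epsilon\to0$. We obtain $X_M\ls c_MM^{-1/2}$, with an absolute constant. Consequently
$$N\|h_N\|_2+N^{3/4}\|h_N\|_{12/5}+N\sigma(N,[0,t_1])\ls\delta^{1/2},\qquad\|h_N\|_{\dot H^{1/2}}^2\ls\sum_{M>N}c_M^2.$$
All the assumed bounds have improved. Hence they hold on the whole part of $[0,K]$ where $u$ exists.

There $\Pi_Nu$ is bounded in $L^5_x$. By Littlewood--Paley theory and Bernstein's inequality, $\|h_N\|_{L^5L^5}^2\ls\sum_{M>N}MX_M^2<\infty$. So $u$ extends to $[0,K]$, and the theorem follows.
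\hfill$\Box$

\vspace{0.1cm}
In the original variables, we have shown in particular that on $[0,M_0^2]$
\begin{equation}\label{orig}
\|\nabla\Pi_{M_0}u\|_2^2\ls M_0,\qquad\|h_{M_0}\|_{\dot H^{1/2}}\ls1.
\end{equation}

\section{Applications}\label{secapp}

\noindent{\bf Proof of Corollary \ref{cor}.}
Constants may depend on $f$. Put $T=M_0^2$. Mass conservation and \eqref{orig} give $\|u\|^2_{\dot H^{1/2}}\ls T^{1/4}$ on $[0,T]$. The interaction Morawetz inequality \cite{CKSTT} states that $\|u\|_{L^4L^4}^4\ls\|f\|_2^2\|u\|_{L^\infty\dot H^{1/2}}^2$. So $\phi(t)=\|u(t)\|_4^4$ satisfies $\int_0^T\phi\ls T^{1/4}$.

By the maximal inequality there is $t_0\in[T/2,T]$ with $\int_{t_0-r}^{t_0}\phi\ls rT^{-3/4}$ for all $r\le t_0$. By the dispersive estimate,
$$\Big\|\int_0^{t_0}e^{i(t-s)\Delta}F(u)\,ds\Big\|_{L^8((t_0,\infty);L^4)}\ls\int_0^{t_0}\frac{\phi(s)^{3/4}}{(t_0-s)^{5/8}}\,ds\ls T^{-3/16}.$$
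Since $e^{it\Delta}f\in L^8L^4$, the free evolution of $u(t_0)$ is arbitrarily small in $L^8((t_0,\infty);L^4)$ when $M_0$ is large. By the Hardy--Littlewood--Sobolev inequality, the Duhamel integral of $F(u)$ is $O(\|u\|_{L^8L^4}^3)$ in $L^8L^4$. A continuity argument, and time reversal, give $u\in L^8(\R;L^4)$.

Strichartz estimates and the fractional chain rule now yield $\jb D^{1/2}u\in L^{8/3}(\R;L^4)$ and $\jb D^{1/2}F(u)\in L^{8/5}(\R;L^{4/3})$. This proves scattering.

By the linear local smoothing estimate and the Christ--Kiselev lemma \cite{CK}, every $w$ satisfies
\begin{equation}\label{ls}
\sup_R\frac1R\int_I\!\int_{|x|<R}|\nabla w|^2\ls\inf_{t\in I}\|w(t)\|_{\dot H^{1/2}}^2+\||D|^{1/2}\LL w\|_{L^{8/5}L^{4/3}}^2.
\end{equation}
By density, a bounded time interval therefore does not contribute to the limit in \eqref{nlvv}. For $\pm t\ge t_1$, \eqref{ls} allows us to replace $u$ by $e^{it\Delta}f_\pm$, with an error which is uniform in $R$ and tends to $0$ as $t_1\to\infty$.

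It remains to compute each half of \eqref{vv}. Let $\hat g\in C_0^\infty(\R^3\setminus0)$, with the unitary Fourier transform. By stationary phase, uniformly in $R$,
$$\int_{|x|<R}|\partial_re^{it\Delta}g|^2dx=\int_{2|t\xi|<R}|\xi|^2|\hat g|^2d\xi+o(1)\qquad\text{as }|t|\to\infty.$$
The left hand side decays rapidly for $|t|\ge CR$. So each half line contributes $\frac12\|g\|_{\dot H^{1/2}}^2$, and by \eqref{ls} this extends to all $g\in\dot H^{1/2}$. This proves \eqref{nlvv}. If the limit is zero, then $f_+=0$, and $u=0$ by mass conservation.
\hfill$\Box$

\end{document}
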